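# On the equivariant Cheeger–Müller theorem for real analytic torsion forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the equivariant analytic torsion form of Bismut–Lott and Bismut–Goette with a topological torsion built from the Borel regulator. The fibration, the fiberwise action of a compact Lie group and the equivariant flat bundle are arbitrary, and no fiberwise Morse function is needed. For a group element of infinite order the formula has a further term, made of torsion forms of principal torus bundles. The proof uses a sequence of higher gluing formulas, which extend the analytic torsion to a cochain on the cobordism category. As an application, the periods of the equivariant torsion classes of the trivial flat bundle are rational combinations of Hurwitz zeta values.

**Contents**

0. Introduction
1. Fibrations cut along several hypersurfaces
2. The higher gluing formulas
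3. Comparison with the topological torsion

## 0. Introduction

Reidemeister, Franz and de Rham introduced torsion in order to classify lens spaces and rotations of spheres, so group actions have belonged to the subject from the start. Ray and Singer [RS] defined an analytic counterpart. Cheeger [C] and Müller [Mü] proved that the two invariants agree for unitary flat bundles, and Bismut and Zhang [BZ1] compared them for all flat bundles. The equivariant theorem is due to Lott and Rothenberg [LR], Lück [Lü], and Bismut and Zhang [BZ2].

Bismut and Lott [BL] extended the analytic torsion to smooth fibrations, where it becomes an even form on the base. Topological higher torsions were constructed by Igusa and Klein [I1] and by Dwyer, Weiss and Williams [DWW]. Bismut and Goette [BG] defined the equivariant torsion form, and computed it when there is an invariant fiberwise Morse function satisfying the Smale transversality conditions. In general no such function exists. The same hypothesis limits the gluing formula of Zhu [Z], whose proof relies on their theorem.

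Without a group action, the hypothesis has been weakened in several ways. Goette [Go] removed the transversality condition. Puchol, Zhang and Zhu [PZZ1] proved the gluing formula in general, and Yan [Y] gave a second proof. Together with Igusa's axioms [I2], this yields a comparison theorem for the trivial flat bundle [PZZ2], and for holonomy in a finite subgroup of $GL_n(\mathbb Q)$ [FZ]. Puchol and Yan [PY] allow birth-death points for unitary flat bundles, but keep transversality. Fibrations with compact structure group were studied by Bunke [Bu]. In this paper we prove a comparison theorem for every equivariant fibration with closed fibers.

Let $M\to S$ be a smooth fibration with closed $m$-dimensional fiber $Z$, and let $F$ be a flat complex vector bundle on $M$. Let a compact Lie group $G$ act on the fibers and on $F$, and let $g\in G$. Only the closed subgroup generated by $g$ plays a role, so we **assume** that it is $G$. In particular $G$ is abelian. Choose invariant data $(T^HM,g^{TZ},h^F)$, and let $H=H(Z,F)$ be the flat bundle of fiberwise cohomology.

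We fix $k\geq1$, since degree zero is covered by [BZ2]. Put $f(x)=xe^{x^2}$. We write $\mathscr T_g(M)$ for the component of degree $2k$ of the torsion form [BG, Def. 3.31], and $f_g$ for the component of degree $2k+1$ of the equivariant odd characteristic form of a flat bundle. Then

$$d\mathscr T_g(M)=\int_{Z_g}e(TZ_g,\nabla^{TZ_g})f_g(F,h^F)-f_g(H,h_{L^2}).\tag{0.1}$$

For any invariant metric $h^H$, put $\mathscr T_g(M,h^H)=\mathscr T_g(M)+\widetilde f_g(h^H,h_{L^2})$, where $\widetilde f_g(h,h')$ is the usual transgression of $f_g(H,h')-f_g(H,h)$. Modulo exact forms, a $2k$-form is determined by its integrals over closed oriented $2k$-manifolds mapping to $S$. So in the statements below, $S$ is such a manifold.

We now describe the topological side. The cochain complexes of the fibers are represented by a flat superconnection on $H$ with no term of degree zero. This *minimal model* $\mathscr H_M$ has a finite-dimensional torsion form $T_g(\mathscr H_M)$; see (1.11).

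In Section 2.1 we define a rational chain complex $\mathscr C$ which computes the homology of the cobordism category of $G$-manifolds with flat bundles. A generator is a family of composable cobordisms over a simplex, with finite-dimensional models of their cochain complexes. The fibration $M$ defines a cycle $\sigma(M)$ of degree $2k+1$. There are two cocycles of degree $2k+2$ on $\mathscr C$.

- The cocycle $\mu$ is the local term of (0.1), with its boundary contributions. It vanishes for unitary flat bundles.
- The cocycle $\mathbf B$ depends only on the finite-dimensional models. It represents the Borel regulator on the algebraic $K$-theory of representations of $G$, evaluated at $g$ (Proposition 2.3).

**Theorem 0.1 (Higher gluing formulas).** *There is a cochain $\mathbf T$ of degree $2k+1$ on $\mathscr C$ such that, for every chain $c$ and every fibration $M$,*

$$\langle\mathbf T,\partial c\rangle=\langle\mathbf B-\mu,c\rangle,\qquad \langle\mathbf T,\sigma(M)\rangle=\int_S\big(\mathscr T_g(M,h^H)-T_g(\mathscr H_M)\big).\tag{0.2}$$

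For a single cobordism, the first identity is a version of (0.1). For two it is a gluing formula, valid at the level of forms. For more cobordisms it expresses the compatibility of the different orders of gluing.

The following fibrations take the place of the spheres in the proofs of Cheeger and Müller. Let $\Gamma\subset G$ be a closed subgroup and $Q\to S$ a principal $G/\Gamma$-bundle. Let $F$ be a flat $G$-bundle on $Q$, and $N$ a Euclidean $G$-bundle on $Q$ with $N^\Gamma=0$. Let $U$ be a Euclidean bundle of even rank on $S$. We call

$$L=S(U\oplus\mathbb R)\times_S S(N\oplus\mathbb R),$$

with the pull-back of $F$, a *linear fibration*. We give it the geometric data of Section 3.3, and the $L^2$-metric on cohomology. If $G/\Gamma$ is a torus of positive dimension, put

$$\ell_g(L)=2\mathscr T_g(Q,F)+2(-1)^{\operatorname{rk}N}\mathscr T_g(Q,F\otimes o(N)).\tag{0.3}$$

Otherwise put $\ell_g(L)=0$. Our main result is the following.

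**Theorem 0.2.** *For every $M$ there are linear fibrations $L_i\to S_i$, rational numbers $\lambda_i$ and a chain $c$ such that*

$$\partial c=\sigma(M)-\sum_i\lambda_i\sigma(L_i).\tag{0.4}$$

*For any such choice, define the topological torsion*

$$\tau_g(M,c)=\langle\mathbf B,c\rangle+\int_ST_g(\mathscr H_M)-\sum_i\lambda_i\int_{S_i}T_g(\mathscr H_{L_i}).$$

*Then*

$$\int_S\mathscr T_g(M,h^H)=\tau_g(M,c)-\langle\mu,c\rangle+\sum_i\lambda_i\int_{S_i}\ell_g(L_i).\tag{0.5}$$

*If $g$ has finite order, the last term vanishes. If $F$ is unitary, $c$ can be chosen with unitary flat bundles only, and then $\langle\mu,c\rangle=0$.*

In particular, for $g$ of finite order and $F$ unitary, the topological torsion is independent of the choice of such a chain, and it equals the analytic torsion. The theorem also has arithmetic consequences. Put

$$\mathcal Z_k(e^{2\pi ix})=\sum_{v\in x+\mathbb Z,\ v\neq0}\frac1{v^k|v|}.$$

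**Corollary 0.3.** *Let $F$ be the trivial line bundle. Assume that $\pi_1(S)$ acts trivially on $H$, and let $h^H$ be parallel. Then there are rational numbers $r_\chi$, indexed by the characters of $G$ and almost all zero, such that for every topological generator $g$ of $G$,*

$$\int_S\mathscr T_g(M,h^H)=(2\pi i)^{-k}\sum_\chi r_\chi\,\mathcal Z_k(\chi(g)).$$

The numbers $(2\pi i)^{-k}\mathcal Z_k(\chi(g))$ are those which occur for circle bundles (Lemma 3.4). So a general fibration, however exotic its smooth structure, produces no other transcendental numbers.

The topological torsion $\tau_g$ is defined in this paper. For trivial $G$ we do not prove that it agrees with the invariants of [I1] or [DWW]; Remark 3.3 gives a uniqueness statement instead.

Several earlier ideas enter the proof. We cut by deforming a transmission condition, following Vishik [V] and Lesch [Le]. The use of a mapping cone to compare torsions goes back to the relative torsion studied in [BFK]. Bökstedt and Madsen [BM] mapped the cobordism category to algebraic $K$-theory, and Raptis and Steimle [RaS] used this map to reprove the index theorem of [DWW]. Doubling arguments are borrowed from [I2] and [Z]. The two main outside results we use are the equivariant local index theorem of [BG] and the theorem of Galatius, Madsen, Tillmann and Weiss [GMTW]. We use neither the Witten deformation nor an earlier gluing formula.

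Section 1 contains the analysis. In Section 2 we prove Theorem 0.1. In Section 3 we prove Theorem 0.2 and Corollary 0.3.

## 1. Fibrations cut along several hypersurfaces

In this section we construct a closed odd form on a cube whose coordinates open or close a collection of cuts. Section 1.1 introduces the objects, and Section 1.2 the form. Sections 1.3 and 1.4 describe its behavior for small and large time.

All objects are $G$-equivariant, and $G$ acts trivially on bases, which may have corners. Put $I=[0,1]$. In fiber integrals the differentials of the fiber are written on the left, so that

$$\int_{I^n}d\alpha=(-1)^nd\int_{I^n}\alpha+\sum_{j=1}^n(-1)^{j-1}\Big(\int_{x_j=1}\alpha-\int_{x_j=0}\alpha\Big).\tag{1.1}$$

### 1.1. Cobordisms and finite-dimensional models

**Definition 1.1.** A *$p$-fold cobordism* over $S$ is a fibration $W=W_1\cup\dots\cup W_p$ with compact $m$-dimensional fibers and a flat bundle $F$, where $W_j$ is a fiberwise cobordism from $Y_{j-1}$ to $Y_j$. The *walls* $Y_0,\dots,Y_p$ are disjoint, possibly empty, and come with germs of collars. The data $(T^HW,g^{TZ},h^F)$ are part of the structure and are products on the collars. A $0$-fold cobordism is a single wall.

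The face $\partial_0$ removes $W_1$, and the face $\partial_p$ removes $W_p$. For $0<j<p$, the face $\partial_j$ forgets the wall $Y_j$.

Let $E(W)$ be the complex of $F$-valued forms on the total space which, near each wall, are pulled back from that wall, and which vanish near $Y_p$. It is a differential graded module over $\Omega(S)$. The forms vanishing on $W_{j+1}\cup\dots\cup W_p$ form a subcomplex $E_{\le j}$, and $E_{\le j}/E_{\le j-1}=E(W_j)$.

By a *flat complex* we mean a $\mathbb Z$-graded Hermitian bundle $V$ of finite rank with a flat superconnection of total degree one.

**Definition 1.2.** A *model* of $W$ is a flat complex $V$ with an orthogonal decomposition $V_1\oplus\dots\oplus V_p$, and an $\Omega(S)$-linear chain map $\varphi:\Omega(S,V)\to E(W)$, subject to two conditions.

1. Each $V_{\le j}=V_1\oplus\dots\oplus V_j$ is a subcomplex, and $\varphi$ maps it to $E_{\le j}$.
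2. The induced maps $\Omega(S,V_j)\to E(W_j)$ are isomorphisms on fiberwise cohomology.

A *map of models* consists of graded isometric bundle embeddings $V_j\to V'_j$ commuting with the superconnections and with $\varphi$.

A model of $W$ induces a model of each face. If $M$ has closed fibers, it is a $1$-fold cobordism with empty walls. A *minimal model* $\mathscr H$ is then a model with underlying bundle $(H,h^H)$, whose superconnection is $\nabla^H$ plus terms of form degree at least two, and for which $\varphi$ induces the identity of $H$. The homological perturbation lemma provides one in which $\varphi^{[0]}$ is the harmonic embedding.

### 1.2. The form $\Phi$

Let $\mathscr E$ be the mapping cone $E(W)\oplus\Omega(S,V[1])$ of a chain map $\varphi$. We allow $V=0$ or $W=\emptyset$. As in [BL, §3], its differential is a flat superconnection $A'$ on the orthogonal sum of $V[1]$ and the bundles of vertical forms on the pieces $W_j$. Let $A''$ be its formal adjoint and $\mathsf N$ the number operator.

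A *cut* is a subcomplex $E_{\le j}\oplus\Omega(S,V'[1])$, with $V'\subset V$ a graded subbundle. Suppose that we are given $n$ cuts whose orthogonal projections $P_1,\dots,P_n$ commute. Over $(0,1]^n\times(0,\infty)\times S$, with coordinates $(a,t)$ on the first two factors, put

$$\rho=t^{\mathsf N/2}\prod_la_l^{P_l},\qquad C'=\rho A'\rho^{-1},\qquad C''=\rho^{-1}A''\rho,\qquad X=\tfrac12(C''-C').$$

Since the cuts are subcomplexes,

$$X=X_{a,t}+\sum_lP_l\,\eta_l+\mathsf N\frac{dt}{2t},\qquad \eta_l=\frac{da_l}{a_l},\tag{1.2}$$

where $X_{a,t}$ is polynomial in $a$. Write $X=X_0+B$, with $X_0$ of form degree zero and $B$ of positive form degree.

Let $\mathcal S$ be the space of sections which are smooth on each closed piece, and write $u_j$ for the component on $W_j$. Let $\nu_j$ be the product of the $a_l$ over the cuts containing $W_j$ but not $W_{j+1}$. Put $\nu_0=\nu_p=0$ and $u_0=u_{p+1}=0$. Let $y$ be the collar coordinate. We define $\mathcal S'$ and $\mathcal S''$ respectively by the conditions

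$$i_{Y_j}^*u_j=\nu_j\,i_{Y_j}^*u_{j+1},\qquad\text{and}\qquad (\iota_{\partial_y}u_{j+1})|_{Y_j}=\nu_j(\iota_{\partial_y}u_j)|_{Y_j},\tag{1.3}$$

for $0\le j\le p$. Then $C'$ preserves $\mathcal S'$ and $C'^2=0$. Likewise $C''$ preserves $\mathcal S''$, and $C''^2=0$ on $\mathcal S''$. We consider $X$ on $\mathcal D=\mathcal S'\cap\mathcal S''$.

Fold the collar of an interior wall, so that a form becomes a $\mathbb C^2$-valued form on a half collar. Then (1.3) imposes the absolute boundary condition on the component along $(\nu_j,1)$, and the relative one on the component along $(1,-\nu_j)$. A unitary gauge transformation supported in the collar, and smooth in $\nu_j\in I$, moves these lines to the axes. So, locally on the parameter space, $X_0$ is a smooth family of skew-adjoint elliptic boundary problems with fixed domain, plus an operator of finite rank. This remains true at $a_l=0$, where we treat the $\eta_l$ as independent odd variables.

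The operator $B$ is nilpotent. It is a sum of terms of order zero [BL, Prop. 3.9] and of finite rank, so it is bounded on the Sobolev spaces of the pieces. It need not preserve $\mathcal D$.

For $z\notin i\mathbb R$, the resolvent $(z-X)^{-1}$ is thus a finite sum of products of $(z-X_0)^{-1}$ and $B$. It maps $\mathcal S$ onto $\mathcal D$, and it is smooth in the parameters with values in the Schatten class of order $m+1$. For an entire function $\psi$ decreasing rapidly in the strip $|\operatorname{Re}z|\le1$, we define $\psi(X)$ by the Cauchy integral over the boundary of the strip. Factoring out powers of $(2-X)^{-1}$ shows that $\psi(X)$ is trace class, has a piecewise smooth kernel, and depends smoothly on the parameters. Put

$$\Phi(\mathscr E)=(2\pi i)^{-k}\operatorname{Tr}_s[g\,f(X)]^{(2k+1)}.$$

For a flat Hermitian bundle this is $f_g$. For closed fibers, the definition of the torsion form reads

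$$\mathscr T_g(M)=-\int_{0<t<\infty}\Phi(E(M)).\tag{1.4}$$

**Lemma 1.3.** *The form $\operatorname{Tr}_s[ge^{X^2}]$ has degree zero, and equals the Lefschetz number $\chi_g(\mathscr E)$. Adding a scalar $1$-form to $X$ does not change $\Phi$. Moreover,*

$$\Phi(\mathscr E[1])=-\Phi(\mathscr E),\qquad \Phi(\mathscr E\otimes\mathscr E')=\chi_g(\mathscr E')\Phi(\mathscr E)+\chi_g(\mathscr E)\Phi(\mathscr E').\tag{1.5}$$

*Proof.* Replace $B$ by $sB$. The derivative of $R=(z^2-X^2)^{-1}$ in $s$ is $(XR)BR+RB(XR)$. Hence the derivative of $e^{X^2}$ is

$$\int_0^1\Big(Xe^{vX^2}Be^{(1-v)X^2}+e^{vX^2}BXe^{(1-v)X^2}\Big)dv.$$

As $X$ and $B$ are odd, the two terms have opposite supertraces. So we may take $s=0$, and the first claim is the McKean–Singer formula. For a scalar $1$-form $\eta$ we have $f(X+\eta)=f(X)+\eta e^{X^2}$, and only the degree one part of the supertrace changes. Finally, on a graded tensor product $X$ is the sum of two anticommuting operators, which gives (1.5). ∎

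**Proposition 1.4.** *The form $\Phi$ is closed and extends smoothly to $I^n\times(0,\infty)\times S$. Its restriction to $a_l=1$ is the form obtained by omitting the $l$-th cut, and a wall with $\nu_j=1$ may be forgotten. Its restriction to $a_l=0$ is the sum of the forms of the $l$-th subcomplex and of its quotient, with the induced cuts.*

*Proof.* Assume first that all $a_l>0$. Let $v\in\mathcal S'$ and $u=(z^2-X^2)^{-1}v$, so that $u$ and $Xu$ lie in $\mathcal D$. Since $C''u-C'u=2Xu$, both $C'u$ and $C''u$ lie in $\mathcal D$. Now

$$2XC'u=C''C'u=-4X^2u-C'C''u.$$

The middle expression lies in $\mathcal S''$. The last lies in $\mathcal S'$, because $X^2u=z^2u-v$. Thus $XC'u\in\mathcal D$, and

$$X^2C'u=-\tfrac14C'C''C'u=C'X^2u.$$

So $C'$ commutes with $(z^2-X^2)^{-1}$, and hence with $e^{X^2}$, on $\mathcal S'$. It follows that, on $\mathcal S'$,

$$[C',f(X)]=-2X^2e^{X^2}=-2\big(Xe^{X^2/2}\big)^2.$$

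The right side is a multiple of the square of an odd trace class operator, so its supertrace against $g$ is zero.

We evaluate the left side term by term. The connection in $C'$ differentiates along vector fields tangent to the walls, and contributes $d\operatorname{Tr}_s[gf(X)]$. The bounded terms contribute zero. So does the vertical differential: compress to the finite spectral subspaces of its Laplacian, which it preserves, and pass to the limit. Hence $\Phi$ is closed.

Next write $\Phi=\sum_J\eta_J\wedge\psi_J$, where the $\psi_J$ contain no $da_l$ and are smooth on the closed cube. At $a_l=0$, both the operator and (1.3) split, and $X=(X_{\rm sub}+\eta_l)\oplus X_{\rm quot}$. By Lemma 1.3, $\psi_J$ vanishes there whenever $l\in J$. So $\psi_J$ is divisible by $\prod_{l\in J}a_l$. This proves smoothness and the formula for $a_l=0$.

For $\nu_j=1$, condition (1.3) says that $u$ is continuous across the wall. This gives the formula for $a_l=1$. ∎

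### 1.3. Small time

For a $1$-fold cobordism with fiber $Z$, write $e$ for the Euler form of the manifold of integration, and put

$$\mu(W)=\int_{Z_g}e\,f_g(F,h^F)+\frac12\int_{Y_{0,g}}e\,f_g(F,h^F)-\frac12\int_{Y_{1,g}}e\,f_g(F,h^F).\tag{1.6}$$

All three are fiber integrals, and we keep their component of degree $2k+1$.

**Proposition 1.5.** *Give $E(W)$ the cuts $E_{\le1},\dots,E_{\le p-1}$. As $t\to0$, uniformly on $I^{p-1}\times S$,*

$$\Phi|_t=\sum_j\mu(W_j)+O(\sqrt t),\qquad \iota_{\partial_t}\Phi=O(t^{-1/2}).\tag{1.7}$$

*Proof.* For closed fibers and any compact group, (1.7) is the local index theorem of [BG, Ch. 3], which extends [BL, Thms. 3.16, 3.21].

Let $p=1$. As in [Z], double $W$ along $Y_0$, and then along the two copies of $Y_1$. This gives a closed fibration with two commuting reflections $s_0,s_1$. Our boundary problem is the part which is even for $s_0$ and odd for $s_1$. Thus

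$$\Phi=\tfrac14(\Phi_g+\Phi_{gs_0}-\Phi_{gs_1}-\Phi_{gs_0s_1}).$$

The four fixed sets are made of four copies of $Z_g$, two copies of $Y_{0,g}$, two copies of $Y_{1,g}$, and nothing. This gives (1.7).

For general $p$ it suffices to prove

$$\Phi(E(W))=\sum_j\Phi(E(W_j))+O(t^\infty).\tag{1.8}$$

Let $X^{\rm sp}$ be given by (1.2), but with all $\nu_j=0$ in (1.3). By Lemma 1.3, its form is the sum in (1.8). We have

$$f(x)=\frac1{\sqrt{4\pi}}\int_{\mathbb R}\frac u2e^{-u^2/4}e^{ux}\,du.\tag{1.9}$$

The group $e^{uX}$ has propagation speed $\sqrt t/2$, by Duhamel's formula for the local perturbation $B$. Cut off the integral at $|u|\le\varepsilon/\sqrt t$, with $\varepsilon$ small compared with the collars. The resolvent and its derivatives are polynomially bounded in $z$ and $1/t$. So the discarded part contributes $O(t^\infty)$, with all derivatives.

By finite propagation, the difference between the supertraces for $X$ and for $X^{\rm sp}$ is therefore a sum of contributions of the interior walls, up to $O(t^\infty)$. The contribution of $Y_j$ equals the same difference for $Y_j\times[-1,1]$, with one wall at $0$ and with the scalar $\sum_{l>j}\eta_l$ added to both operators.

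This scalar has no effect, by Lemma 1.3. The cylinder and its two halves are products of $Y_j$ with intervals. Each interval has Lefschetz number zero, since one end is absolute and the other relative. Its form $\Phi$ is also zero, being a form of degree at least three on the $(a_j,t)$-plane. So the contribution vanishes by (1.5).

The estimates hold with derivatives, so they survive division by the $a_l$. This proves (1.8). ∎

### 1.4. Large time and minimal models

Suppose that $\mathscr E$ is fiberwise acyclic at every point of the closed cube. Then $X_0$ has a spectral gap of size $\sqrt t$, while $B$ stays bounded for $t\ge1$. So $\Phi$ and its derivatives decay exponentially as $t\to\infty$.

Let $M$ have closed fibers, let $V$ be a model, and let $C(V)$ be its cone, with the single cut $E(M)$. Put

$$\xi(V)=-\int_{0<t\le1}\Phi(E(M))-\int_{a\in I}\Phi(C(V))|_{t=1}-\int_{t\ge1}\Phi(C(V))|_{a=1}.\tag{1.10}$$

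By (1.1) and Propositions 1.4 and 1.5, $d\xi(V)=\mu(M)-\Phi(V)|_{t=1}$. For a minimal model put

$$T_g(\mathscr H)=-\int_{t\ge1}\Phi(\mathscr H).\tag{1.11}$$

Here $X=\frac12\omega(H,h^H)+\mathsf N\,dt/2t+O(t^{-1/2})$, where $\omega(H,h^H)=(h^H)^{-1}\nabla^Hh^H$. Lemma 1.3, applied to each $H^i$, shows that the integral converges. Moreover $dT_g(\mathscr H)=\Phi(\mathscr H)|_{t=1}-f_g(H,h^H)$.

**Proposition 1.6.** *Modulo exact forms, $\xi(\mathscr H)+T_g(\mathscr H)=\mathscr T_g(M,h^H)$.*

*Proof.* Two minimal models $\varphi_0,\varphi_1$ are the ends of a minimal model over $I\times S$. Indeed, $\varphi_0$ is homotopic to $\varphi_1\psi$, where $\psi$ is a chain map with $\psi^{[0]}=1$. One uses this homotopy, the gauge transformations $1+s(\psi-1)$, and a path of metrics. The differential of $\xi+T_g$ is $\mu-f_g(H,h^H)$, so both sides of the claim change by the same transgression. We may therefore assume that $h^H=h_{L^2}$ and that $\varphi^{[0]}$ is the harmonic embedding.

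Apply (1.1) to $\Phi(C(\mathscr H))$ on the rectangle $0\le a\le1$, $1\le t\le T$. On $a=0$ this form is $\Phi(E(M))-\Phi(\mathscr H)$. In view of (1.4), it remains to show that

$$\lim_{T\to\infty}\int_{a\in I}\Phi(C(\mathscr H))|_{t=T}=0.\tag{1.12}$$

Put $v=a\sqrt T$. The integral becomes $\int_0^{\sqrt T}\beta(v,T)\,dv/v$. On the orthogonal complement of the harmonic forms, $X_0$ is $\sqrt T$ times a fixed invertible operator. On $H\oplus H[1]$ it is $v$ times a fixed invertible operator. The component $\varphi^{[j]}$ is multiplied by $vT^{-j/2}$. Hence $B$, its derivative in $v$, and $\partial_vX_0$ are uniformly bounded, when $dv/v$ is treated as a variable.

Since $\beta(0,T)=0$ by Proposition 1.4, we get $|\beta|\le Cv$ for $v\le1$. For $1\le v\le\sqrt T$, the Schatten norm of $(2-X)^{-1}$ is $O(1/v)$, so $|\beta|\le C/v$.

For fixed $v$, the resolvent converges in Schatten norm, as $T\to\infty$, to that of the compression to $H\oplus H[1]$. By [BL, Prop. 3.14], this compression is the operator $X$ for the tensor product of $(H,\nabla^H,h_{L^2})$ with the complex $\mathbb C\xrightarrow{v}\mathbb C$. Its form $\Phi$ vanishes by (1.5). Dominated convergence gives (1.12). ∎

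## 2. The higher gluing formulas

In this section we integrate $\Phi$ over cubes. Section 2.1 defines $\mathscr C$ and shows that the choice of models is immaterial. Section 2.2 treats changes of model, and Section 2.3 treats the walls and proves Theorem 0.1. Section 2.4 identifies $\mathbf B$ with the Borel regulator.

### 2.1. The chain complex $\mathscr C$

We fix one of three classes of flat $G$-bundles: all of them, the unitary ones with parallel metrics, or the trivial line bundle alone. Manifolds and bundles are embedded in Euclidean spaces, as in [GMTW, §2.2], so that pull-back is strictly functorial.

Let $\mathscr C_{p,r,q}$ be the rational vector space generated by the $p$-fold cobordisms over $\Delta^q$ together with a chain $V^0\to\dots\to V^r$ of maps of models. There are three commuting boundary operators, each an alternating sum of faces. They are $\partial^{W}$ for the walls, $\partial^V$ for omitting a model, and $\partial^\Delta$ for the simplex. Let $\mathscr C$ be the total complex, with

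$$\partial=\partial^W+(-1)^p\partial^V+(-1)^{p+r}\partial^\Delta.$$

Natural forms on the bases define cochains by integration over $\Delta^q$. For $M\to S$ as in the introduction, choose a minimal model $\mathscr H_M$ and triangulate $S$. The fundamental cycle of $S$ then gives a cycle $\sigma(M)\in\mathscr C_{1,0,2k}$.

**Lemma 2.1.** *The category of models of a $p$-fold cobordism over $\Delta^q$ has contractible nerve. Hence forgetting the models is a quasi-isomorphism from $\mathscr C$ to the chain complex of cobordisms alone.*

*Proof.* Let $E$ be the subspace of $G$-finite vectors in $E(W)$. Call $(U,\varphi)$ a *premodel* if it satisfies Definition 1.2 without condition 2. We first show that every premodel embeds in a model.

By parallel transport along a radial contraction of $\Delta^q$, the filtered module $\Omega(\Delta^q,U)$ is isomorphic to $\Omega(\Delta^q)\otimes U_0$, with $U_0$ a finite-dimensional filtered complex. Representations of $G$ are semisimple, and the graded pieces of $E$ have finite-dimensional cohomology. So the image of $U_0$ lies in a finite-dimensional subcomplex $U_1\subset E$ whose graded pieces have the same cohomology as those of $E$. The mapping cylinder of $\Omega(\Delta^q,U)\to\Omega(\Delta^q)\otimes U_1$ is a model containing $U$. Taking $U=0$ shows that models exist.

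Now let $j\mapsto V(j)$ be a functor from a finite partially ordered set $J$ to models. Form the homotopy colimits

$$\widetilde V(j)=\bigoplus_{i_0<\dots<i_n\le j}V(i_0)[n],\qquad U=\bigoplus_{i_0<\dots<i_n}V(i_0)[n],$$

with the direct sum metrics. Each $\widetilde V(j)$ is a model, and $U$ is a premodel. Embed $U$ in a model $\widehat U$, and let $\operatorname{Cyl}(j)$ be the cylinder of $\widetilde V(j)\to V(j)$. The natural maps of models

$$V(j)\to\operatorname{Cyl}(j)\leftarrow\widetilde V(j)\to\widehat U$$

contract the functor to a constant one. So the nerve is contractible. ∎

The proof uses only that $E$ is a filtered differential graded module of $G$-finite vectors whose graded pieces have finite-dimensional cohomology.

### 2.2. Changing the model

Suppose that a complex has an increasing filtration by $n$ cuts, with graded pieces $A_0,\dots,A_n$. Put

$$\langle A_0|\cdots|A_n\rangle=\int_{I^n}\Phi|_{t=1},\qquad \{A_0|\cdots|A_n\}=\int_{I^n\times[1,\infty)}\Phi.$$

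The second is defined when all the pieces are acyclic. The notation is understood to remember the whole filtered complex. Let $A_{j-1}A_j$ be the subquotient obtained by omitting the $j$-th cut, and put

$$\partial A=(A_1|\cdots|A_n)+\sum_{j=1}^n(-1)^j(\cdots|A_{j-1}A_j|\cdots)+(-1)^{n+1}(A_0|\cdots|A_{n-1}).$$

For $n=0$ put $\partial A=0$.

On the face where the $j$-th parameter is zero, $\Phi$ is a sum of two forms. One depends only on the earlier parameters of the cube, and the other only on the later ones. The integral of the first is zero unless $j=n$, and that of the second is zero unless $j=1$. So (1.1) gives

$$(-1)^nd\langle A\rangle=\langle\partial A\rangle,\qquad(-1)^{n+1}d\{A\}=\{\partial A\}+(-1)^n\langle A\rangle.\tag{2.1}$$

Consider now a $p$-fold cobordism with a chain of models $V^0\to\dots\to V^r$. Write $E=E(W)$, and let $C^0$ be the cone of $V^0$. Let $R^j=V^j/V^{j-1}$. We keep the $p-1$ cuts given by the walls as additional parameters, so that all the brackets below are forms on $I^{p-1}\times S$. The complexes $C^0$ and $R^j$ are acyclic over this whole cube, since their graded pieces for the walls are acyclic. Put

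$$\begin{aligned}b_r&=\langle V^0|R^1|\cdots|R^r\rangle+(-1)^r\{R^1|\cdots|R^r\},\\ \gamma_r&=\langle E|V^0[1]|R^1[1]|\cdots|R^r[1]\rangle+(-1)^r\{C^0|R^1[1]|\cdots|R^r[1]\}.\end{aligned}$$

The second term of $b_0$ is zero. For a sequence $x=(x_r)$ of such forms put $(Dx)_r=\delta^Vx_{r-1}+(-1)^rdx_r$, where $\delta^V$ is dual to $\partial^V$. Forms which do not involve a model are placed in degree $r=0$.

**Lemma 2.2.** *We have $D\gamma=b-\langle E\rangle$ and $Db=0$.*

*Proof.* Write $b=b'+b''$ and $\gamma=\gamma'+\gamma''$ for the displayed summands. Put $\kappa_r=\langle C^0|R^1[1]|\cdots|R^r[1]\rangle$.

Apply the first identity of (2.1) to $\gamma'_r$. Removing $E$ gives $-b'_r$, by (1.5). Merging $E$ with $V^0[1]$ gives $-\kappa_r$. The remaining faces give $\delta^V\gamma'_{r-1}$ if $r\geq1$, and $\langle E\rangle$ if $r=0$. Thus

$$D\gamma'=b'+\kappa-\langle E\rangle.$$

Apply the second identity to $\gamma''_r$. Removing $C^0$ gives $-\{R^1|\cdots|R^r\}$, and the other faces are those of $\partial^V$ with the opposite sign. Thus

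$$D\gamma''=b''-\kappa.$$

Adding gives the first claim, and applying $D$ gives the second. ∎

The identity $Db=0$ holds for any chain of flat complexes of this kind, since we may replace $E$ by $V^r$ in the argument.

Finally put

$$x=-\gamma-\int_{0<t\le1}\Phi(E).$$

By Lemma 2.2 and Proposition 1.5,

$$Dx=\sum_j\mu(W_j)-b.\tag{2.2}$$

### 2.3. Proof of Theorem 0.1

Call a natural family $y=(y_{p,r})$ of forms on $I^{p-1}\times S$ *additive* if it has the following two properties.

- On $a_j=1$ it is the form attached to $\partial_jW$.
- On $a_j=0$ it is the sum of the forms attached to $(W_1,\dots,W_j)$ and to $(W_{j+1},\dots,W_p)$.

By Proposition 1.4, the families $x$, $b$ and $\sum_j\mu(W_j)$ are additive. For an additive $y$ put

$$(\mathcal Iy)_{p,r}=(-1)^{r(p-1)}\int_{I^{p-1}}y_{p,r},\qquad(\mathcal Iy)_{0,r}=0.$$

Apply (1.1). The faces $a_j=1$ give the interior faces $\partial_j$. As in (2.1), the faces $a_j=0$ give only $\partial_0$ and $\partial_p$. With $\delta^W$ dual to $\partial^W$, we obtain

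$$(\mathcal IDy)_p=-\delta^W(\mathcal Iy)_{p-1}-(-1)^pD(\mathcal Iy)_p.\tag{2.3}$$

The right side is minus the coboundary of $\mathcal Iy$ in $\mathscr C$. Define

$$\mathbf T=\mathcal Ix,\qquad\mathbf B=\mathcal Ib,\qquad\mu=\mathcal I\Big(\sum_j\mu(W_j)\Big).$$

The cochain $\mu$ is (1.6) for $(p,r)=(1,0)$, and is zero otherwise. By (2.2) and (2.3), the coboundary of $\mathbf T$ is $\mathbf B-\mu$. On a closed fibration with a model $V$, we have $\mathbf T_{1,0}=\xi(V)$. So the second identity in (0.2) is Proposition 1.6. This proves Theorem 0.1. ∎

For example, the component $(p,r)=(2,0)$ is the gluing formula

$$\mathbf T(W_1)+\mathbf T(W_2)-\mathbf T(W)+d\,\mathbf T(W_1,W_2)=\langle V_1|V_2\rangle.$$

### 2.4. The cocycle $\mathbf B$ and the Borel regulator

Forget $W$ and $\varphi$ in the definition of $\mathscr C$, and keep only chains of filtered flat complexes whose successive quotients have acyclic graded pieces. Let $\mathscr K$ be the geometric realization. The cocycle $\mathbf B$ is pulled back from $\mathscr K$.

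We denote by $\operatorname{reg}:K_{2k+1}(\mathbb C)\to\mathbb R$ the Borel regulator, normalized as the pairing with the class of the form $f$ of the universal flat bundle.

**Proposition 2.3.** *The space $\mathscr K$ is the delooping of the algebraic $K$-theory space of finite-dimensional representations of $G$. The class of $\mathbf B$ is primitive. On $\pi_{2k+2}\mathscr K=\bigoplus_\chi K_{2k+1}(\mathbb C)$ it is given, up to the sign of the suspension, by*

$$(\kappa_\chi)\longmapsto\sum_\chi\chi(g)\operatorname{reg}(\kappa_\chi).$$

*Proof.* Fix $p$ and $q$. Consider the category of all filtered differential graded modules over $\Omega(\Delta^q)$ which are locally $G$-finite and whose graded pieces have finite-dimensional cohomology. Its morphisms are the maps which are quasi-isomorphisms on the graded pieces.

By the proof of Lemma 2.1 and Quillen's Theorem A, our category of flat complexes maps to it by a homotopy equivalence. By the Poincaré lemma, its homotopy type does not depend on $q$. For $q=0$ it is the $p$-th term of Waldhausen's construction $wS_\bullet$ [W] for perfect complexes of representations. This identifies $\mathscr K$.

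The cocycle $\mathbf B$ is additive under orthogonal direct sums, so its class is primitive. On a flat bundle $V$ in degree zero it equals $f_g(V)=\sum_\chi\chi(g)f(V_\chi)$. This determines its loop class, because $BGL(\mathbb C)^\delta$ has the homology of a component of $K(\mathbb C)$. ∎

## 3. Comparison with the topological torsion

In Section 3.1 we state two propositions and deduce Theorem 0.2. They are proved in Sections 3.2 and 3.3. Section 3.4 contains the proof of Corollary 0.3.

### 3.1. The main result

**Proposition 3.1.** *For each of the three classes of flat bundles, $\sigma(M)$ is homologous in $\mathscr C$ to a rational combination of cycles of linear fibrations.*

**Proposition 3.2.** *For a linear fibration, $\mathscr T_g(L)=\ell_g(L)$.*

*Proof of Theorem 0.2.* Proposition 3.1 gives (0.4). Evaluate $\mathbf T$ on this identity. By Theorem 0.1,

$$\int_S\big(\mathscr T_g(M,h^H)-T_g(\mathscr H_M)\big)-\sum_i\lambda_i\int_{S_i}\big(\mathscr T_g(L_i)-T_g(\mathscr H_{L_i})\big)=\langle\mathbf B-\mu,c\rangle.$$

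With Proposition 3.2 this is (0.5). If $g$ has finite order, then $G$ is finite and $\ell_g=0$. If $F$ is unitary, we work in the unitary class, where $\mu=0$. ∎

**Remark 3.3.** The same argument characterizes the analytic torsion. A cochain with coboundary $\mathbf B-\mu$ which agrees with $\mathbf T$ on linear fibrations agrees with it on every $\sigma(M)$. If $G$ is trivial and $m$ is odd, there are no linear fibrations, and no normalization is needed.

### 3.2. Reduction to linear fibrations

By Lemma 2.1 we may forget the models. The homology class of $\sigma(M)$ does not depend on the embeddings or on the geometric data, since these are contractible choices. We write $\sim$ for homology.

*Step 1: doubling.* Let $M=M_1\cup_YM_2$, regarded as a $2$-fold cobordism from the empty set to itself. It gives a chain with boundary $[M_1]+[M_2]-\sigma(M)$, where the brackets denote the chains of the two cobordisms over $S$. Use the same relation for $M$ read in the opposite direction, and for the doubles $DM_1$ and $DM_2$. We get

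$$2\sigma(M)\sim\sigma(DM_1)+\sigma(DM_2).\tag{3.1}$$

Taking $Y$ empty also shows that $\sigma$ is additive under disjoint unions.

The compact manifold $M$ has finitely many isotropy groups. Let $\Gamma$ be a maximal one. Then $Q=M^\Gamma$ is a principal $G/\Gamma$-bundle over a fibration $Y'\to S$ with closed fibers. Its normal bundle $N$ satisfies $N^\Gamma=0$.

Let $M_1$ be an invariant fiberwise tubular neighborhood of $Q$. By radial parallel transport, $F$ is pulled back from $Q$ on $M_1$. So

$$DM_1=P(Y'):=S(N\oplus\mathbb R),$$

with the pulled back flat bundle. The other double $DM_2$ has fewer isotropy groups than $M$. By (3.1) and induction, it suffices to treat $P(Y')$. We may assume that $Y'$ is connected, and we let $n$ be the dimension of its fibers.

*Step 2: the cobordism category.* Let $(N_0,F_0)$ be the restriction of $(N,F)$ to one orbit. The triple $(Q,N,F)$ is a principal bundle over $Y'$ for the group $\mathbb G$ of equivariant automorphisms of $(G/\Gamma,N_0,F_0)$, preserving the chosen class of flat bundles. We topologize $\mathbb G$ so that paths act on $F_0$ by parallel transport. It is then a covering group of a compact Lie group.

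The construction $P$ applies to every $n$-dimensional cobordism with a principal $\mathbb G$-bundle, and it respects walls. Up to contractible choices, it therefore induces a map

$$H_*(B\mathrm{Cob}_n(B\mathbb G);\mathbb Q)\longrightarrow H_*(\mathscr C),$$

which sends $\sigma(Y')$ to $\sigma(P(Y'))$. Here $\mathrm{Cob}_n(B\mathbb G)$ is the ordinary cobordism category of unoriented $n$-manifolds with a map to $B\mathbb G$.

The theorem of Galatius, Madsen, Tillmann and Weiss [GMTW, Main Theorem with tangential structures] says that the Pontryagin–Thom construction is a weak equivalence

$$B\mathrm{Cob}_n(B\mathbb G)\simeq\Omega^{\infty-1}\big(MTO(n)\wedge B\mathbb G_+\big).$$

The class $\sigma(Y')$ comes from the suspension $S^1\wedge S_+$, so it is primitive. Rationally, the primitive homology of a component of an infinite loop space injects into the homology of the spectrum. By the Thom isomorphism, $\sigma(Y')$ is thus determined by the image of the fundamental class of $Y'$ in

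$$H_{2k+n}(BO(n)\times B\mathbb G;\mathbb Q^w),\tag{3.2}$$

where $\mathbb Q^w$ is the orientation system of the universal $n$-plane bundle.

If $n$ is odd, the group (3.2) is zero, and $\sigma(Y')\sim0$.

If $n$ is even, $H^*(BO(n);\mathbb Q^w)$ is a free module on the Euler class over $H^*(BO(n);\mathbb Q)$. So the cap product with the Euler class identifies (3.2) with $H_{2k}(BO(n)\times B\mathbb G;\mathbb Q)$. By Thom's theorem, every element of this group is a rational combination of closed oriented manifolds $S_i$, carrying an $n$-plane bundle $U_i$ and a principal $\mathbb G$-bundle.

Consider the sphere bundle $S(U_i\oplus\mathbb R)\to S_i$, with the pulled back $\mathbb G$-bundle. Its vertical Pontryagin classes are those of $U_i$, and its fiber has Euler characteristic two. So its class in (3.2) corresponds to $2[S_i]$. Hence

$$\sigma(Y')\sim\sum_i\lambda_i\,\sigma\big(S(U_i\oplus\mathbb R)\big).$$

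The construction $P$ turns these sphere bundles into linear fibrations. This proves Proposition 3.1. ∎

### 3.3. The torsion of a linear fibration

We use round metrics on the spheres, and horizontal distributions coming from invariant Euclidean connections. On $Q$ we choose a connection and an invariant metric, and $h^F$ is pulled back from $Q$.

Choose a subtorus $A\subset G$ which covers the identity component of $G/\Gamma$ with finite kernel $\Lambda$. We require that $A$ act on $N$ by parallel transport. This is achieved by subtracting from an invariant connection its moment, paired with the connection form of $Q$.

*Proof of Proposition 3.2.* First let $U'$ be any Euclidean $G$-bundle of rank $n$ on $S$. Consider $S(U'\oplus\mathbb R)$ with trivial coefficients. By [BL, Prop. 3.9], every term of $X-n\,dt/4t$ is odd and contains exactly one of the operators $\widehat c(e_i)=e^i\wedge{}+\iota_{e_i}$.

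Conjugation by $\widehat c(e_1)\cdots\widehat c(e_n)$, which is Poincaré duality, therefore multiplies this operator by $(-1)^{n+1}$. It multiplies $g$ by $\det(g|U')=(-1)^{n-\operatorname{rk}U'^g}$. By Lemma 1.3,

$$\Phi\big(S(U'\oplus\mathbb R)\big)=0\qquad\text{if }\operatorname{rk}U'^g\text{ is even}.\tag{3.3}$$

Apply this to $U$. By (1.5) we get $\Phi(L)=2\Phi(P)$, where $P=S(N\oplus\mathbb R)$. There are three cases.

*$G/\Gamma$ is disconnected.* Since $g$ generates $G$, it preserves no component of the orbit. So $\Phi(P)=0$.

*$\Gamma=G$.* Then $N^g=0$, and $F$ is pulled back from $S$. By (1.5) and (3.3), $\Phi(P)$ is a multiple of $f_g(F,h^F)$. It has no $dt$-component, so the torsion form vanishes.

*$G/\Gamma$ is a torus of positive dimension.* Locally on $S$, write $Q=Q'/\Lambda$, where $Q'$ is a principal $A$-bundle. By our choice of connection, $P=(Q'\times_S\Sigma)/\Lambda$ with product data, where $\Sigma$ is a sphere bundle over $S$. The group $A\times\Gamma$ acts on $Q'\times_S\Sigma$, and $\Phi_g(P)$ is the average of $\Phi_{\widetilde g}(Q'\times_S\Sigma)$ over the lifts $\widetilde g=(a,\gamma)$ of $g$.

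The Lefschetz number of $\widetilde g$ on the torus is zero. On the sphere it is $1+(-1)^{\operatorname{rk}N}\det(\gamma|N)$. Since $\widetilde g$ acts on $o(N)$ by $\det(\gamma|N)$, formula (1.5) gives

$$\Phi(P)=\Phi(Q,F)+(-1)^{\operatorname{rk}N}\Phi(Q,F\otimes o(N)).$$

Integrating over $t$ gives (0.3). ∎

The torsion of a principal torus bundle is computed by Fourier series, as in [BL, §4]. We need the case of trivial coefficients.

**Lemma 3.4.** *Let $Q\to S$ be a principal $G/\Gamma$-bundle, where $G/\Gamma$ is a torus. If its dimension is at least two, then $\mathscr T_g(Q,\mathbb C)=0$. If $G/\Gamma$ is identified with the circle by a character $\chi$, then*

$$\int_S\mathscr T_g(Q,\mathbb C)=\pm\frac{(2k+1)!}{2^{2k+1}(k!)^2}\,(2\pi i)^{-k}\,\mathcal Z_k(\chi(g))\int_Sc_1(Q)^k,$$

*with a sign depending only on $k$ and on conventions.*

*Proof.* Let $\Omega$ be the curvature of $Q$. On the Fourier mode $n$, the operator $X-\mathsf N\,dt/2t$ is $\widehat c(\pi i\sqrt t\,n+\Omega/2\sqrt t)$, up to the signs of $n$ and $\Omega$. Its square is scalar. The supertrace of $\mathsf N$ on the exterior algebra is $0$ in dimension at least two, and $-1$ in dimension one. This proves the first claim.

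For the circle $\mathbb R/\mathbb Z$, with $\chi(g)=e^{2\pi ix}$, we obtain

$$\mathscr T_g=\pm\frac{(2\pi i)^{-k}\Omega^k}{2^{k+1}k!}\int_0^\infty t^{-k/2}\sum_ne^{-2\pi inx}f^{(k+1)}(\pi in\sqrt t)\,\frac{dt}t.$$

By (1.9) and Poisson summation, the sum over $n$ equals

$$(4\pi)^{-1/2}\,t^{-(k+3)/2}\sum_{v\in x+\mathbb Z}(2v)^{k+2}e^{-v^2/t}.$$

Integrating term by term gives the formula. ∎

### 3.4. Proof of Corollary 0.3

We work with the trivial line bundle, so that $\mu=0$. The relation (0.4) depends on $G$ but not on its generator $g$. After replacing each $S_i$ by a finite cover, we may assume that the cohomology bundle of $L_i$ is trivial. Its $L^2$-metric is parallel.

*The terms $\ell_g$.* Let $Q^o$ be the orientation cover of $N$. Then $\mathscr T_g(Q,o(N))=\mathscr T_g(Q^o,\mathbb C)-\mathscr T_g(Q,\mathbb C)$. Either $Q^o$ is, locally on the base, two copies of $Q$, or it is a principal bundle for a quotient of $G$. If that quotient is disconnected, its torsion is zero. So by Lemma 3.4 the terms $\ell_g$ have the required form.

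*The term $\tau_g$.* A minimal model $\mathscr H$ is filtered by the subcomplexes $H^{<j}$, whose successive quotients are constant. Use these as cuts. Up to a scalar factor, the rescaling by $t^{\mathsf N/2}$ is the diagonal $a_1=\dots=a_m=t^{-1/2}$ of the cube. Replace this diagonal by the path along the edges which raises $a_1,\dots,a_m$ from $0$ to $1$ in turn. Since $\Phi$ is closed,

$$T_g(\mathscr H)=\sum_j\langle H^{<j}|H^j\rangle\qquad\text{modulo exact forms}.$$

The extensions $H^{<j}\subset H^{\le j}$ define a chain in $\mathscr K$ with $p=2$. Its boundary is $\sum_j\sigma(H^j)-\sigma(\mathscr H)$, and $\mathbf B$ takes the value $\int T_g(\mathscr H)$ on it. Each constant family $\sigma(H^j)$ bounds a chain of constant families, on which $\mathbf B$ vanishes. Adding these chains, for $M$ and for the $L_i$, to the image of $c$, we obtain a class

$$z\in H_{2k+2}(\mathscr K;\mathbb Q)\qquad\text{with}\qquad\tau_g(M,c)=\langle\mathbf B,z\rangle.$$

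Write $G=G^0\times C$, with $G^0$ a torus and $C$ finite cyclic. The inclusion of the $G^0$-invariant forms in $E(W)$ is a quasi-isomorphism on each graded piece. By de Rham's theorem, the map from the cobordism category to $\mathscr K$ is therefore the complexification of the map to the delooping of $K(\mathbb Q[C])$ given by rational singular cochains.

The filtration by $H^{<j}$ is the canonical truncation, and the trivializations of the $H^j$ can be chosen over $\mathbb Q$. So $z$ also comes from the delooping of $K(\mathbb Q[C])$. By Proposition 2.3, there is $\kappa\in K_{2k+1}(\mathbb Q[C])\otimes\mathbb Q$, independent of $g$, such that

$$\tau_g(M,c)=\sum_{\chi\in\widehat C}\chi(g)\operatorname{reg}(\chi_*\kappa).\tag{3.4}$$

The algebra $\mathbb Q[C]$ is a product of cyclotomic fields. By the theorems of Borel [Bo] and Beilinson [Be] (see [N]), $K_{2k+1}(\mathbb Q(\mu_d))\otimes\mathbb Q$ is spanned by elements indexed by the primitive $d$-th roots of unity. At an embedding which sends the root to $\zeta$, the regulator of such an element is a fixed rational multiple of

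$$\mathcal L(\zeta)=\operatorname{Re}\big[(2\pi i)^{-k}\operatorname{Li}_{k+1}(\zeta)\big].$$

For the comparison of normalizations, see [BL, §1] and [Bur].

Hence (3.4) is a rational combination of sums $\sum_\zeta\zeta^{-l}\mathcal L(\zeta)$ over the primitive $d$-th roots. In each of them, $e^{2\pi il/d}$ is the value at $g$ of a fixed character of $C$. Summing the series gives, for every divisor $d'$ of $d$,

$$\sum_{\zeta^{d'}=1}\zeta^{-l}\mathcal L(\zeta)=\tfrac12(2\pi id')^{-k}\,\mathcal Z_k(e^{2\pi il/d'}).$$

By Möbius inversion, $\tau_g(M,c)$ has the required form. The corollary now follows from (0.5). ∎
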